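\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\I}{Im}
\DeclareMathOperator{\Ree}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title[Exponentially small inelasticity of two NLS solitons]{Exponentially small inelasticity in the collision of two solitons with the same mass for $1d$ Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two stable solitons with the same frequency $\omega$, opposite phases and small velocities $\pm v$, for a one-dimensional Schr\"odinger equation with polynomial nonlinearity. Moutinho proved that their collision is elastic up to $O(v^{k})$ for every $k$. We prove that the defect is at most $\exp(-(1-o(1))\pi\lambda_{1}/(2\sqrt{\omega}v))$, where $\lambda_1$ is the spectral gap of the linearized operator. We also prove that the collision is inelastic, with a defect at least $e^{-C/v}$, for every non-cubic nonlinearity and every admissible frequency outside a discrete set. If in addition the soliton has no internal mode, the defect equals $\exp(-(1+o(1))\pi\sqrt{\omega}/(2v))$. This applies to the focusing-defocusing cubic-quintic NLS.
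\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLS}
iu_{t}+u_{xx}+F'(|u|^{2})u=0,\qquad (t,x)\in\R^{2},
\end{equation}
where $F$ is a real polynomial with
\begin{equation}\tag{H1}
F(0)=F'(0)=0.
\end{equation}
Its $H^1$ solutions conserve the Hamiltonian, the mass and the momentum,
\[
H(u)=\frac12\int|u_{x}|^{2}-F(|u|^{2}),\qquad Q(u)=\int|u|^{2},\qquad M(u)=\I\int\bar uu_{x}.
\]
The cubic equation, for which $\deg F=2$, is integrable and its solitons collide elastically \cite{ZS}. The main non-integrable example is the cubic-quintic model
\begin{equation}\label{CQ}
iu_{t}+u_{xx}+a|u|^{2}u+b|u|^{4}u=0,\qquad a>0,\ b\neq0.
\end{equation}

Let $\omega>0$ be such that, for some $y_0>0$,
\begin{equation}\tag{H2}
F(y^{2})<\omega y^{2}\ \text{ for }0<y<y_{0},\qquad F(y_{0}^{2})=\omega y_{0}^{2},\qquad F'(y_{0}^{2})>\omega.
\end{equation}
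Then $\phi''-\omega\phi+F'(\phi^{2})\phi=0$ has a unique even positive solution $\phi_{\omega}\in H^{1}(\R)$, see \cite{BL}. We assume the stability condition of \cite{W86,GSS},
\begin{equation}\tag{H3}
\frac{d}{d\omega}Q(\phi_{\omega})>0,
\end{equation}
and we call such frequencies admissible. The linearization of \eqref{NLS} at $e^{i\omega t}\phi_\omega$ is generated by
\[
A=\begin{pmatrix}0&L_{-}\\-L_{+}&0\end{pmatrix},\qquad L_{-}=-\partial_{x}^{2}+\omega-F'(\phi_{\omega}^{2}),\quad L_{+}=L_{-}-2\phi_{\omega}^{2}F''(\phi_{\omega}^{2}).
\]
Its spectrum is purely imaginary, and we set
\[
\lambda_{1}=\min\{\nu>0:\ i\nu\in\operatorname{spec}A\}\in(0,\omega].
\]
Thus $\lambda_{1}=\omega$ exactly when there is no internal mode, that is, no eigenvalue in $i(0,\omega)$.

For $v>0$ and $\zeta\in\R$, let
\[
W_{\zeta}(x)=e^{-ivx/2}\phi_{\omega}(x-\zeta)-e^{ivx/2}\phi_{\omega}(x+\zeta).
\]
Throughout the paper, $u$ is the solution of \eqref{NLS} which satisfies, for some $c>0$,
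\begin{equation}\label{pure}
\norm{u(t)-e^{i(\omega-v^{2}/4)t}\,\overline{W_{vt}}}_{H^{1}}=O(e^{-ct})\qquad\text{as }t\to+\infty.
\end{equation}
For its existence and uniqueness see \cite{MM06,CF,Mo}. Uniqueness implies that $u$ is odd in $x$, and this is the only way in which we use it. As in \cite{Mo}, the collision is followed backward in time. Its defect is
\[
\mathbf d(t)=\inf_{\gamma\in\R,\ \zeta\geq0}\norm{u(t)-e^{i\gamma}W_{\zeta}}_{H^{1}}.
\]
Moutinho \cite{Mo} proved that, for each $k$ and all small $v$, one has $\mathbf d(t)<v^{k}$ for $t\leq-|\ln v|^{4/3}/v$. Our first theorem replaces $v^k$ by an exponential with an explicit rate.

\begin{theorem}\label{upper}
Assume (H1)--(H3), and let $0<\varepsilon<1$. If $v>0$ is small enough, then $u$ is global, and there are $C^{1}$ functions $\zeta,\gamma$ such that, for all $t\leq0$,
\[
\norm{u(t)-e^{i\gamma(t)}W_{\zeta(t)}}_{H^{1}}+|\dot\zeta(t)+v|+\Big|\dot\gamma(t)-\omega+\frac{v^{2}}{4}\Big|
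\leq e^{-\sqrt{\omega}v|t|/2}+\exp\Big(-(1-\varepsilon)\frac{\pi\lambda_{1}}{2\sqrt{\omega}\,v}\Big).
\]
\end{theorem}

A lower bound has to exclude the cubic equation, for which $Q(\phi_{\omega})$ is a multiple of $\sqrt\omega$. It is enough to assume that this relation fails to first order at the given frequency:
\begin{equation}\tag{H4}
2\omega\frac{d}{d\omega}Q(\phi_{\omega})\neq Q(\phi_{\omega}).
\end{equation}

\begin{theorem}\label{lower}
Assume (H1)--(H4). There is $C>0$ such that, if $v>0$ is small enough, then
\[
\mathbf d(t)\geq|t|^{-C}e^{-C/v}\qquad\text{for all }t\leq-v^{-4}.
\]
If moreover $\lambda_{1}=\omega$, then for every $\varepsilon>0$ and all sufficiently small $v$,
\[
\mathbf d(t)\geq|t|^{-C}\exp\Big(-(1+\varepsilon)\frac{\pi\sqrt{\omega}}{2v}\Big)\qquad\text{for all }t\leq-v^{-4}.
\]
\end{theorem}

In particular, $u$ does not satisfy the analogue of \eqref{pure} as $t\to-\infty$. The two theorems together give the exact exponential order.

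\begin{corollary}\label{exact}
Assume (H1)--(H4) and that $\phi_\omega$ has no internal mode. Then
\[
\lim_{v\to0^{+}}v\,\ln\Big(\sup_{t\leq-v^{-4}}\mathbf d(t)\Big)=-\frac{\pi\sqrt{\omega}}{2}.
\]
\end{corollary}

\begin{remark}
We check in the Appendix that, whenever $\deg F\geq3$, (H4) holds at all admissible frequencies outside a discrete set. For \eqref{CQ} it holds at every admissible frequency. For $a=1$, $b=-1$, the admissible range is $0<\omega<3/16$, and Corollary \ref{exact} applies at least for $0<\omega\leq9/50$.
\end{remark}

\begin{remark}
By Galilean invariance, the results extend to velocities $v_{1}\pm v$. Nothing is gained by letting the speed and the frequency of $W_{\zeta}$ vary near $(v,\omega)$ in the definition of $\mathbf d$. They are determined by the mass and the energy, so the loss in Theorem \ref{lower} is at most a factor $C/v$.
\end{remark}

\begin{remark}
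The following questions are not settled here. We have no lower bound at the exceptional frequencies where (H4) fails. With internal modes we expect the rate of Theorem \ref{upper} to be attained generically, but our two bounds have different constants. Because of the factor $|t|^{-C}$, we do not exclude that $\mathbf d(t)$ tends to zero at a slow rate; a similar restriction appears in the uniqueness theory of multi-solitons \cite{CF}. We also do not revisit the weighted estimates that \cite{Mo} obtains on a finite time interval.
\end{remark}

The closest earlier work is \cite{Mo}, which contains no lower bound. It builds on the analogous result for kinks of the $\phi^{6}$ model \cite{Mo6}, where inelasticity is stated as an open problem. Holmer and Lin \cite{HL} derived the effective dynamics of two distant solitons of the cubic equation. Perelman \cite{Pe} treated the collision of a large soliton with a small one. For generalized KdV equations, inelasticity was proved by Martel and Merle \cite{MM11,MM15} and by Mu\~noz \cite{Mu}; see \cite{PV} for collisions in the Zakharov--Kuznetsov equation. In \cite{MM11}, which treats nearly equal solitons, the defect is a power of the small parameter, so it is visible at a finite order of the expansion. Here it lies beyond all orders.

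Several ideas below come from elsewhere. The reduced equation for the position, the localized momentum correction to the energy, and the monotonicity of the half-line momentum are used in \cite{Mo}. Iterating a number of times inversely proportional to the small parameter, on shrinking complex domains, goes back to Neishtadt \cite{Ne}; see also \cite{KW}. The role of the complex singularities of the slow motion is classical in the splitting of separatrices; for partial differential equations see \cite{SK,GGSZ}. Detecting inelasticity through a spatial tail is in the spirit of \cite{MM11,MM15}.

\begin{notation}
Rescaling $(t,x)$ to $(\omega t,\sqrt\omega x)$ reduces everything to frequency one. From now on $\phi=\phi_{1}$, and $\omega$ denotes a parameter close to $1$. We write
\[
Q_{\omega}=Q(\phi_{\omega}),\qquad Q_{1}'=\partial_{\omega}Q_{\omega}|_{\omega=1},\qquad T=\frac{\pi}{2v},\qquad K=\ln\frac1v.
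\]
We identify $\C$ with $\R^{2}$, so that $i$ becomes the rotation $J$, with $Je_1=e_2$, and conjugation becomes $\mathcal C=\operatorname{diag}(1,-1)$. Equation \eqref{NLS} reads
\[
\Lambda(u):=\partial_{t}u-J\big(u_{xx}+N(u)\big)=0,\qquad N(u)=F'(u\cdot u)u.
\]
These formulas extend to $\C^{2}$-valued functions, with a \emph{bilinear} dot product. Odd functions are identified with functions on $[0,\infty)$ vanishing at $0$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $v$, $t$ and the iteration index $n$, and $o(\cdot)$ refers to $v\to0$.
\end{notation}

\subsection{Outline of the proof}
To leading order, the solitons are located at $\pm d(t)$, where $d(t)=\ln(c_{0}\cosh(vt)/v)$. This function is singular at $t=\pm iT$. In Section \ref{sapp} we construct approximate solutions which are holomorphic in $t$ up to a distance $K$ from these points. Since $d(t)$ is complex, they are defined on a contour through $d(t)$, studied in Section \ref{sback}. Each step of the construction removes a layer of large width $\ell$ from the time domain and gains almost $e^{-\lambda_{1}\ell}$. The steps respect time reversal until the error is almost $e^{-\lambda_{1}T}$. We then give up this symmetry and continue until the error is $e^{-kT}$, for any given $k$. Sections \ref{sen} and \ref{sorb} compare $u$ with the approximate solution, and Section \ref{sup} proves Theorem \ref{upper}.

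Section \ref{slow} proves Theorem \ref{lower}. If the defect is small, then $u$ is nearly real at the turning point, up to a phase. We study a Laplace transform $\mathcal A(\kappa)$ of its imaginary part. For imaginary $\kappa$ it is bounded by the defect. Near $\kappa=1$ it can be computed from the first correction to the phase, and (H4) says that the leading term does not vanish. Sharp upper bounds for $\mathcal A$ then allow us to carry this information to the imaginary axis by analyticity.

\section{Background}\label{sback}

The profile $\phi_{\omega}$ parametrizes the stable manifold of a saddle of a polynomial planar system. Hence it is holomorphic in $(\omega,y)$ for $\omega$ near $1$ and $y$ near $\R$. For large $\Ree(\sqrt\omega y)$, it is an odd convergent power series in $e^{-\sqrt{\omega}y}$. In particular $\phi(y)=a_{\infty}e^{-y}+O(e^{-3\Ree y})$ with $a_\infty>0$. Integration by parts gives
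\begin{equation}\label{2a}
\int_{\R}F'(\phi^{2})\phi\,e^{\pm y}\,dy=2a_{\infty},\qquad\text{and we set}\quad c_{0}=\big(8a_{\infty}^{2}/Q_{1}\big)^{1/2}.
\end{equation}
We use the following classical consequences of (H3), from \cite{W85,W86,GSS}.

\begin{lemma}\label{wein}
The generalized kernel $\mathcal Z$ of $A$ is spanned by $\phi'e_{1}$, $\partial_{\omega}\phi\,e_{1}$, $\phi e_{2}$ and $y\phi e_{2}$. If $r=(r_1,r_2)\in H^1(\R,\R^2)$ is orthogonal to $J\mathcal Z$, then $\int r_{1}L_{+}r_{1}+r_{2}L_{-}r_{2}\gtrsim\norm{r}_{H^{1}}^{2}$. If $Q(g)=Q_{1}$ and the $H^{1}$ distance $\delta$ from $g$ to $\{e^{i\gamma}\phi(\cdot-\zeta)\}$ is small, then $H(g)-H(\phi)\approx\delta^{2}$.
\end{lemma}

For $d\in\C$ with $\Ree d$ large, let $\Gamma_{d}$ be the contour
\[
x=sd\quad(0\leq s\leq1),\qquad x=d+s-1\quad(s\geq1).
\]
Functions on $\Gamma_{d}$ are regarded as functions of $s$, with $\partial_{x}=(\partial_{s}x)^{-1}\partial_{s}$. We put $\langle f,g\rangle=\int_{\Gamma_{d}}f\cdot g\,dx$. For $j=0,1,2$ and $0<\sigma\leq2/3$, the space $X^{j}_{\sigma}(d)$ has the norm
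\[
\norm{w}_{j,\sigma}=\sum_{l\leq j}\norm{e^{\sigma|x-d|}\partial_{x}^{l}w}_{L^{\infty}},
\]
and we require $w(0)=0$ if $j\geq1$. The weights associated with $d$ and $d'$ differ by a factor at most $e^{\sigma|d-d'|}$. When $d$ depends holomorphically on $t$, we write $D_{t}$ for the derivative at fixed $s$. Then
\begin{equation}\label{Dt}
\partial_{t}:=D_{t}-\dot d\min(s,1)\partial_{x},\qquad \frac{d}{dt}\langle f,g\rangle=\langle\partial_{t}f,g\rangle+\langle f,\partial_{t}g\rangle.
\end{equation}
For real $t$ and real $d(t)$, this is the usual $\partial_t$.

Let $V_{d}=N'(\phi(x-d)e_{1})$ and $A_{d}=J(\partial_{x}^{2}-1+V_{d}):X^{2}_{\sigma}\to X^{0}_{\sigma}$. Fix $\vartheta\in(\arcsin\frac23,\frac\pi4)$.

\begin{lemma}\label{res}
Let $0<r_{0}<\nu_{0}<\min(\lambda_{1},1-\sigma^{2})$, and let $\Sigma=\{\nu:\Ree\nu>\nu_{0},\ |\arg\nu|<\vartheta\}$. There is $C$ such that, if $\Ree d$ is large and $|\arg d|$ is small, then
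\[
\norm{(z-A_{d})^{-1}}_{X^{0}_{\sigma}\to X^{j}_{\sigma}}\leq C|z|^{j/2-1}\qquad\text{for }|z|\geq r_{0},\ z\notin\pm i\Sigma,\ j=0,1,2.
\]
The resolvent is holomorphic in $d$. Identify $\Gamma_d$ with $[-|d|,\infty)$ by arclength and extend functions by zero. Then, as $\Ree d\to\infty$ and $\arg d\to0$, the Riesz projection $P_{d}=\frac{1}{2\pi i}\oint_{|z|=r_{0}}(z-A_{d})^{-1}dz$ tends in operator norm to the projection onto $\mathcal Z$ along $(J\mathcal Z)^{\perp}$.
\end{lemma}

\begin{proof}
Write $z=i\nu$. On the eigenspaces of $J$, the resolvent $G_{d}$ of $J(\partial_x^2-1)$ has, up to a factor $\pm i$, the kernel
\[
\frac{1}{2\kappa}\Big(e^{-\kappa(x_{>}-x_{<})}-e^{-\kappa(x+x')}\Big),\qquad\kappa=\sqrt{1\pm\nu}.
\]
Here $x_{<},x_{>}$ are $x,x'$ in their order on $\Gamma_d$. The set where $\Ree\sqrt{1-\nu}\leq\sigma$ is $\{1+(\xi+ib)^{2}:\xi\in\R,\ |b|\leq\sigma\}$. On it, $\Ree\nu\geq1-\sigma^{2}$ and $|\arg\nu|\leq\arcsin\sigma$, so it lies in $\Sigma$. Therefore $\Ree\kappa\geq\sigma+c|\kappa|$ for the values of $z$ under consideration. The same holds for $\kappa e^{i\arg d}$, with $c/2$ in place of $c$. This proves the bounds for $G_{d}$, and its holomorphy in $d$.

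We have
\[
(z-A_{d})^{-1}=G_{d}+G_{d}JV_{d}G_{d}(1-JV_{d}G_{d})^{-1},
\]
which settles the case of large $z$. For $z$ in a compact set, we use the decay of $V_{d}$, which is essentially $e^{-2|x-d|}$. The explicit kernel shows that $V_{d}G_{d}$ and $G_{d}V_{d}$ converge in operator norm, uniformly in $z$, to their analogues $VG$ and $GV$ on $e^{-\sigma|y|}L^{\infty}(\R)$. The operator $JVG$ is compact. Also $1-JVG$ is injective, because an element of its kernel would produce an $L^{2}$ eigenfunction of $A$ with eigenvalue $z$. Thus $(1-JV_{d}G_{d})^{-1}$ exists and converges. Since $\oint G_{d}\,dz=0$, the projection $P_{d}$ converges to the Riesz projection of $A$ at $0$.
\end{proof}

We now introduce the two-soliton ansatz. Suppose that $\I d$ is bounded and $\Ree d$ is large, and put $q=|e^{-d}|$. For $p=(D,P,\omega)$ in a small polydisc of fixed radius centered at $(d,0,1)$, let
\begin{gather*}
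S(x)=e^{JP(x-D)/2}\phi_{\omega}(x-D)e_{1},\qquad\check S(x)=S(-x),\qquad\Phi=S-\check S,\\
I=N(\Phi)-N(S)+N(\check S),\qquad Z_{1}=\partial_{D}\Phi,\quad Z_{2}=\partial_{P}\Phi,\quad Z_{3}=\partial_{\omega}\Phi,\quad Z_{4}=J\Phi .
\end{gather*}
On $\Gamma_{d}$ we have the following bounds, which also hold for derivatives in $x$ and $p$:
\begin{equation}\label{SI}
|S|\lesssim e^{-0.96|x-d|},\qquad|\check S|\lesssim e^{-0.96\Ree(x+d)},\qquad|I|\lesssim q^{1.9}e^{-0.9|x-d|}.
\end{equation}
The last one follows from $|I|\lesssim|S||\check S|(|S|+|\check S|)$.

Let $\mathcal L=-\partial_{x}^{2}+\omega+P^{2}/4-N'(\Phi)$ and $\mathcal M=P\partial_{D}+J\mathcal L$. The equation for $\phi_{\omega}$ gives
\begin{equation}\label{Phieq}
P\partial_{D}\Phi+(\omega+P^{2}/4)J\Phi-J(\Phi_{xx}+N(\Phi))=-JI.
\end{equation}
Differentiating in $p$ and in the phase, we obtain, up to errors obeying the bound for $I$ in \eqref{SI},
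\begin{equation}\label{jordan}
\mathcal MZ_{1}=0,\qquad\mathcal MZ_{2}=-Z_{1}-\tfrac P2Z_{4},\qquad\mathcal MZ_{3}=-Z_{4},\qquad\mathcal MZ_{4}=0.
\end{equation}
At $P=0$, $\omega=1$, the antisymmetric matrix $\langle Z_{j},JZ_{l}\rangle$ is, up to $O(q^{1.9})$, the one whose only nonzero entries are $\langle Z_{2},JZ_{1}\rangle=Q_{1}/4$, $\langle Z_{4},JZ_{3}\rangle=Q_{1}'/2$ and their transposes. It is therefore uniformly invertible in the polydisc. Let $\Pi_{p}$ be the projection along $\operatorname{span}\{Z_{j}\}$ onto $\{w:\langle w,JZ_{l}\rangle=0\text{ for all }l\}$. By Lemma \ref{res},
\begin{equation}\label{PiP}
\norm{\Pi_{p}-(1-P_{d})}_{X_\sigma^{0}\to X_\sigma^{0}}\to0\qquad\text{as }\Ree d\to\infty,\ p-(d,0,1)\to0.
\end{equation}

\begin{lemma}\label{force}
Define $\mathsf m^{0}(p)\in\C^{4}$ by $\sum_{j}\mathsf m^{0}_{j}\langle Z_{j},JZ_{l}\rangle=\langle I,Z_{l}\rangle$ for $1\le l\le4$. There are real constants $c_{1},c_{2}$ such that, in a smaller polydisc, $|\mathsf m^{0}_{1}|+|\mathsf m^{0}_{3}|\lesssim|P|q^{1.9}$ and
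\[
|\mathsf m^{0}_{2}-c_{0}^{2}e^{-2D}|+|\mathsf m^{0}_{4}-c_{1}e^{-2D}|+\big|2\langle S,\check S\rangle-(2a_{\infty}^{2}D+c_{2})e^{-2D}\big|\lesssim(|P|^{2}+|\omega-1|)q^{1.9}+q^{3.6}.
\]
\end{lemma}

\begin{proof}
The functions $\mathsf m^{0}$ and $\langle S,\check S\rangle$ are holomorphic in $p$ and are $O(q^{1.9})$. Changing $P$ to $-P$ changes $\Phi$ to $\mathcal C\Phi$. Hence $\mathsf m^{0}_{1},\mathsf m^{0}_{3}$ are odd in $P$, and the other three functions are even. By the Cauchy estimates, it suffices to treat $P=0$, $\omega=1$.

Put $y=x-D$. In $\langle I,Z_{l}\rangle$ we may replace $I$ by $-a_{\infty}e^{-2D-y}N'(S)e_{1}$, drop the part of $Z_l$ coming from $\check S$, and integrate over $y\in\R$. By \eqref{SI} the error is $O(q^{3.6})$. For $l=1$, \eqref{2a} gives
\[
\tfrac14Q_{1}\mathsf m^{0}_{2}=a_{\infty}e^{-2D}\int_\R e^{-y}\partial_{y}\big(F'(\phi^{2})\phi\big)dy+O(q^{3.6})=2a_{\infty}^{2}e^{-2D}+O(q^{3.6}).
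\]
For $l=3$ we get $\frac12Q_{1}'\mathsf m^{0}_{4}$ on the left, and $e^{-2D}$ times a convergent real integral on the right. Finally,
\[
\langle S,\check S\rangle=a_{\infty}e^{-2D}\int_{-D}^{\infty}\phi e^{-y}dy+O(q^{3.6}),
\]
and this integral equals $a_{\infty}D+\mathrm{const}+O(q^{2})$.
\end{proof}

\section{Approximate solutions}\label{sapp}

From now on,
\[
d(t)=\ln\frac{c_{0}\cosh(vt)}{v},\qquad\text{so that}\qquad\ddot d=c_{0}^{2}e^{-2d}=v^{2}-\dot d^{2}.
\]
Let $L$ be a constant, to be fixed later. We work in the domains
\[
\Omega(h,H)=\{t\in\C:\ |\I t|<\min(h+\Ree t,H)\},\qquad2\leq h\leq T-K,\quad T\leq H\leq LT.
\]
They are convex, contain $[-1,\infty)$, and are stable under translation to the right. Put $\varrho(t)=v+|t-iT|^{-1}+|t+iT|^{-1}$. In these domains,
\begin{equation}\label{rho}
q\approx\varrho\,e^{-v\Ree t},\qquad|\dot d|\lesssim\varrho\lesssim K^{-1},\qquad|\I d|\lesssim1,\qquad\varrho(t+r)\lesssim v+\frac{1}{\varrho(t)^{-1}+r}\quad(r\geq0).
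\end{equation}
So $\Ree d\to\infty$ and $\arg d\to0$ uniformly as $v\to0$, and Section \ref{sback} applies. For $b>1$ and $c>0$, the last inequality shows that integrating $\varrho^{b}e^{-cv\Ree t}$ horizontally from $t$ to $+\infty$ gives $O(\varrho^{b-1}e^{-cv\Ree t})$.

Let $\mathcal X^{j}_{\sigma}(\Omega)$ be the space of functions $w(t)\in X^{j}_{\sigma}(d(t))$ which, together with their $x$-derivatives up to order $j$, are holomorphic in $t\in\Omega$ at fixed $s$. Its norm is
\[
\tn{w}_{j,\sigma}=\sup_{t\in\Omega}q(t)^{-1.8}\norm{w(t)}_{j,\sigma}.
\]

\subsection{The modulation parameters}
Take $w$ in the unit ball of $\mathcal X^{2}_{\sigma}(\Omega)$ and holomorphic functions $p(t),\gamma(t)$. Set
\[
w^{\perp}=\Pi_{p}w,\qquad U=e^{J\gamma}(\Phi+w^{\perp}),\qquad m=\big(\dot D-P,\ \dot P,\ \dot\omega,\ \dot\gamma-\omega-P^{2}/4\big).
\]
By \eqref{Phieq}, the residual $R=e^{-J\gamma}\Lambda(U)$ is
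\begin{equation}\label{R}
R=\sum_{j}m_{j}Z_{j}-JI+(\partial_{t}+J\mathcal L+m_{4}J)w^{\perp}-JN_{2},
\end{equation}
where $N_{2}=N(\Phi+w^{\perp})-N(\Phi)-N'(\Phi)w^{\perp}$. Differentiating $\langle w^{\perp},JZ_{l}\rangle=0$ and integrating by parts, we find
\begin{equation}\label{RZ}
\langle R,JZ_{l}\rangle=\sum_{j}m_{j}\langle Z_{j},JZ_{l}\rangle-\langle I+N_{2}-m_{4}w^{\perp},Z_{l}\rangle-\Big\langle w^{\perp},J\Big(\mathcal MZ_{l}+\sum_{j\leq3}m_{j}\partial_{p_{j}}Z_{l}\Big)\Big\rangle.
\end{equation}
This expression contains no derivative of $w$. By \eqref{jordan}, the condition $R=\Pi_{p}R$ is thus equivalent to a system
\begin{equation}\label{mod}
m=\mathsf m(t,p,w(t)),\qquad\text{with $\mathsf m$ holomorphic and }\mathsf m=\mathsf m^{0}(p)+O(q^{3.6}).
\end{equation}

\begin{lemma}\label{ode}
For small $v$, the system \eqref{mod} has a solution on $\Omega$ such that $\gamma(0)=P(0)=0$, $(P,\omega)\to(v,1)$ as $t\to+\infty$, and
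\begin{equation}\label{ball}
|D-d|\leq\varrho^{3/2},\qquad|P-\dot d|\leq\varrho^{5/2},\qquad|\omega-1|\leq\varrho^{7/4}.
\end{equation}
It depends holomorphically on $w$, is compatible with restriction to smaller domains, and is real for real $t$ if $w$ is. For real $t\geq-1$ and some constant $\alpha_{\infty}=o(1)$,
\begin{equation}\label{dec}
|D-d-\alpha_{\infty}|+|P-\dot d|+|\omega-1|\lesssim v^{3/2}e^{-vt}.
\end{equation}
If $w(-t)=\mathcal Cw(t)$ near $t=0$, then $D,\omega$ are even and $P,\gamma$ are odd.
\end{lemma}

\begin{proof}
For $\alpha=D-d$, $\beta=P-\dot d$ and $\mu=\omega-1$, the system is
\[
\dot\alpha=\beta+\mathsf m_{1},\qquad\dot\beta=-2\ddot d\,\alpha+g,\qquad\dot\mu=\mathsf m_{3},\qquad g=\mathsf m_{2}-c_{0}^{2}e^{-2d}(1-2\alpha).
\]
In the ball defined by \eqref{ball}, Lemma \ref{force} gives
\[
|\mathsf m_{1}|+|\mathsf m_{3}|\lesssim\varrho^{2.9}e^{-1.8v\Ree t},\qquad|g|\lesssim\varrho^{3.6}e^{-1.8v\Ree t}.
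\]
Regard these three functions as given, and integrate horizontally from $+\infty$. We get $|\mu|\lesssim\varrho^{1.9}e^{-v\Ree t}$.

For $\I t\geq0$, the equation $\ddot y=-2\ddot d\,y$ has the solutions $y_{1}=\tanh(vt)$ and $y_{2}=1-v(t-iT)\tanh(vt)$. Their Wronskian is $-v$, and
\[
|y_{1}|+\varrho^{-1}|\dot y_{1}|\lesssim\varrho/v,\qquad|y_{2}|+\varrho^{-1}|\dot y_{2}|\lesssim(v/\varrho)^{2}(1+v|t|).
\]
For $\I t\leq0$, replace $iT$ by $-iT$. In the variation of constants formula, the coefficients of $y_{1}$ and $y_{2}$ are $O(v\varrho^{0.6}e^{-1.5v\Ree t})$ and $O(v^{-2}\varrho^{3.6}e^{-1.5v\Ree t})$. Hence $|\alpha|+\varrho^{-1}|\beta|\lesssim\varrho^{1.6}e^{-v\Ree t}$. To achieve $\beta(0)=0$ we add $\alpha_{\infty}(y_{1},\dot y_{1})$ with $\alpha_{\infty}=O(v^{1.6})$. This preserves the bound $|\alpha|+\varrho^{-1}|\beta|\lesssim\varrho^{1.6}$.

We have defined a map, holomorphic in $(\alpha,\beta,\mu,w)$, which sends the ball \eqref{ball} into $O(K^{-1/10})$ times that ball. By the Cauchy estimates, it is a contraction on the ball of half the radius. Its fixed point is the required $p$, and $\gamma$ follows by integration. The bounds above give \eqref{dec}. Compatibility with restriction and reality follow from uniqueness of the fixed point. The parity statement follows from uniqueness for the Cauchy problem at $t=0$, because $(D,-P,\omega,-\gamma)(-t)$ solves the same system with the same data.
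\end{proof}

We write $U[w]$ and $R[w]$ for the resulting functions. They satisfy $R[w]=\Pi_{p}R[w]$ and $|m|\lesssim q^{1.8}$. On $\{|t|\lesssim T\}$ we have $\gamma-t=o(1)$, since $|\dot\gamma-1|\lesssim\varrho^{7/4}$. By the Cauchy estimates, $p$ and $\gamma$ are uniformly Lipschitz functions of $w$ there, for $\tn{w}_{2,\sigma}\leq1/2$.

\subsection{The iteration}

\begin{theorem}\label{app}
Let $0<\lambda<\lambda_{1}$ and $k\geq1$. There are constants $\sigma_{0}\in(0,2/3)$ and $\ell,L,c>0$ with the following property. For small $v$ there are integers $n_{1}<n_{2}$ and decreasing domains $\Omega_{n}=\Omega(h_{n},H_{n})$, $0\leq n\leq n_{2}$, with
\[
h_{n}\geq cT,\qquad H_{n}\geq(k+5)T,\qquad h_{n}=T-K-n(\ell+3)\ \text{ for }n\leq n_{1},\qquad n_1\approx T.
\]
There are also functions $w_{n}\in\mathcal X^{2}_{2/3}(\Omega_{n})$, real for real $t$, with $\tn{w_{n}}_{2,2/3}\leq1/2$, such that:
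\begin{enumerate}
\item[(a)] $\tn{w_{n}-w_{n-1}}_{2,\sigma_{0}}\lesssim e^{-\lambda n(\ell+3)}$ for $1\leq n\leq n_{1}$, and $\tn{w_{n_{2}}-w_{n_{1}}}_{2,\sigma_{0}}\lesssim e^{-\lambda T}$;
\item[(b)] $U[w_{n}](-t)=\mathcal CU[w_{n}](t)$ for $n\leq n_{1}$ and real $|t|<h_n$;
\item[(c)] $\tn{R[w_{n_{2}}]}_{0,\sigma_{0}}\leq e^{-kT}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ell\geq1$ and $0<\ell_{0}\leq1$ be constants to be chosen. Lowering $h$ and $H$ by $\frac32\ell_{0}$ leaves room for a disc of radius $\ell_{0}$ around each point, and so for a Cauchy estimate of $D_t$.

\textbf{Step 1.} (Linear part of the residual.) We claim that
\begin{equation}\label{lin}
R[w]=(1-P_{d})(D_{t}-A_{d})w+R_{1}[w],
\end{equation}
where $R_{1}$ maps the unit ball of $\mathcal X^{2}_{\sigma}(\Omega(h,H))$ holomorphically into a ball of radius $o(1)$ in $\mathcal X^{0}_{\sigma}(\Omega(h-\frac32\ell_{0},H-\frac32\ell_{0}))$.

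Apply $\Pi_{p}$ to \eqref{R}. The first sum disappears. The terms $I$, $m_{4}w^{\perp}$ and $N_{2}$ are $o(q^{1.8})$. Write $w^{\perp}=w-\sum b_{j}Z_{j}$, with $b_j=O(q^{1.8})$. Since $|\dot p|=o(1)$, \eqref{jordan} shows that $\Pi_{p}(\partial_{t}+J\mathcal L)(b_{j}Z_{j})=o(q^{1.8})$. Next, $(\partial_{t}+J\mathcal L)w=(D_{t}-A_{d})w+o(q^{1.8})$ by \eqref{Dt} and \eqref{ball}, and $(D_{t}-A_{d})w=O(q^{1.8})$. Now \eqref{PiP} proves the claim. By the Cauchy estimates, $R_{1}$ has Lipschitz constant $o(1)$ on the ball of radius $1/2$.

\textbf{Step 2.} (An approximate inverse.) Let $\theta\in\{\pi/2,\pi/4\}$ and $\xi_{\pm}=\ell e^{\mp i\theta}$. Let $\mathcal B=\mathcal B_{+}\cup\mathcal B_{-}$, where $\mathcal B_{\pm}$ is the positively oriented boundary of $\pm i\Sigma$. In the closure of $\pm i\Sigma$ we have $\Ree(z\xi_{\pm})\geq c\ell|z|$, because $\vartheta<\pi/4$. If $\theta=\pi/2$, we also have $\Ree(z\xi_{\pm})\geq\nu_{0}\ell$. For $f\in\mathcal X^{0}_{\sigma}$ and such $z$, set
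\[
g(t,z)=\int_{0}^{\xi_{\pm}}e^{-z\xi}f(t+\xi)\,d\xi-\frac{f(t)}{z}.
\]
Integration by parts shows that $g=O(|z|^{-2})$ and that
\[
(D_{t}-z)g=e^{-z\xi_{\pm}}f(t+\xi_{\pm})-z^{-1}D_{t}f(t).
\]
In particular $\int_{\mathcal B}g\,dz=0$. Define
\[
B_{d}=\frac{1}{2\pi i}\int_{\mathcal B}(z-A_{d})^{-1}\frac{dz}{z}=-\frac{1}{2\pi i}\oint_{|z|=r_{0}}(z-A_{d})^{-1}\frac{dz}{z},\qquad
\mathcal Gf=B_{d}f+\frac{1}{2\pi i}\int_{\mathcal B}(z-A_{d})^{-1}g\,dz,
\]
with $d=d(t)$. Then $A_{d}B_{d}=1-P_{d}$. By Lemma \ref{res}, $\tn{\mathcal Gf}_{2,\sigma}\lesssim\tn{f}_{0,\sigma}$ on the set of points $t$ for which the $\ell_{0}$-neighborhoods of the segments $t+[0,\xi_{\pm}]$ lie in the domain of $f$.

When $D_{t}$ falls on the resolvent, the Cauchy estimate in $d$ gives a factor $O(|\dot d|)=o(1)$. For the other terms we use $(D_{t}-A_{d})(z-A_{d})^{-1}g=(z-A_{d})^{-1}(D_{t}-z)g+g$, with $d$ frozen. The two terms $B_{d}D_{t}f$ cancel, and we obtain
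\begin{equation}\label{par}
(D_{t}-A_{d})\mathcal Gf=-(1-P_{d})f+\sum_{\pm}E_{\pm}f(t+\xi_{\pm})+o(\tn f_{0,\sigma}),
\end{equation}
where
\[
E_{\pm}=\frac{1}{2\pi i}\int_{\mathcal B_{\pm}}e^{-z\xi_{\pm}}(z-A_{d})^{-1}dz.
\]
We have $\norm{E_{\pm}}\leq Ce^{-\nu_{0}\ell}$ if $\theta=\pi/2$, and $\norm{E_{\pm}}\leq Ce^{-c\ell}$ if $\theta=\pi/4$. Here $C$ and $c$ come from Lemma \ref{res} and do not depend on $\ell,\ell_{0},L$.

By deformation of contours, $\mathcal G$ does not depend on $\sigma$ or $\nu_{0}$. It preserves reality. Since $\mathcal CA_{d}\mathcal C=-A_{d}$ and $d$ is even, for $\theta=\pi/2$ it maps functions with $f(-t)=-\mathcal Cf(t)$ to functions with $w(-t)=\mathcal Cw(t)$.

\textbf{Step 3.} (One iteration.) Let $w^{+}=w+\mathcal GR[w]$, and suppose that $w$ and $w^{+}$ lie in the ball of radius $1/2$. By \eqref{PiP}, $P_{d}R[w]=P_{d}\Pi_{p}R[w]$ is $o(\tn{R[w]}_{0,\sigma})$. The weights at $t$ and $t+\xi_{\pm}$ differ by a factor $1+o(1)$. So \eqref{lin} and \eqref{par} give
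\begin{equation}\label{gain}
\tn{R[w^{+}]}_{0,\sigma}\leq\big(Ce^{-\nu\ell}+o(1)\big)\tn{R[w]}_{0,\sigma},\qquad\tn{w^{+}-w}_{2,\sigma}\lesssim\tn{R[w]}_{0,\sigma},
\end{equation}
where $\nu=\nu_{0}$ if $\theta=\pi/2$ and $\nu=c$ if $\theta=\pi/4$. The left-hand sides are taken on a smaller domain. If $\theta=\pi/2$, it suffices to lower $h$ and $H$ by $\ell+3$. If $\theta=\pi/4$, the quantity $\Ree t-|\I t|$ does not decrease along the segments $t+[0,\xi_\pm]$. It then suffices to lower $h$ by $3\ell_{0}$ and $H$ by $\ell+3$.

\textbf{Step 4.} (Choice of the constants.) Fix $\lambda'\in(\lambda,\lambda_{1})$ and $\sigma_{0}\in(0,2/3)$ with $1-\sigma_{0}^{2}>\lambda'$. We apply \eqref{gain} to the same sequence with both $\sigma=\sigma_{0}$ and $\sigma=2/3$. For $\sigma_{0}$ we take $\nu_{0}>\lambda'$. Choose $\ell$ so large that, for small $v$, the factor in \eqref{gain} is at most $1/2$ in all four cases, and at most $e^{-\lambda'(\ell+3)}$ when $\sigma=\sigma_{0}$ and $\theta=\pi/2$. Then choose $\ell_{0}$ with $12k\ell_{0}<1-\lambda/\lambda'$, and $L=k+7+2k(\ell+3)$.

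Start from $w_{0}=0$ on $\Omega(T-K,LT)$. By \eqref{SI}, $\tn{R[0]}_{0,2/3}=o(1)$. Perform
\[
n_{1}=\Big\lfloor\frac{\lambda T}{\lambda'(\ell+3)}\Big\rfloor
\]
iterations with $\theta=\pi/2$, followed by $\lceil2kT\rceil$ iterations with $\theta=\pi/4$. All iterates have norm $o(1)$, by summation of a geometric series. The bounds on $h_{n},H_{n}$ and the properties (a) and (c) follow from \eqref{gain}. Property (b) follows by induction from Lemma \ref{ode} and the end of Step 2.
\end{proof}

In the rest of the paper, $U=U[w_{n_{2}}]$. Since $U[w_{n_{1}}](0)$ is real-valued, property (a) gives
\begin{equation}\label{ImU}
\norm{\I U(0)}_{H^{1}}\lesssim e^{-\lambda T}.
\end{equation}
By \eqref{dec}, $U(t)$ converges exponentially, as $t\to+\infty$, to a translate in time and phase of the profile in \eqref{pure}. Hence there are $\gamma_{*}\in\R$ and $t_{*}=(K+O(1))/v$ such that
\[
\tilde u(t):=e^{i\gamma_{*}}u(t+t_{*})
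\]
satisfies $\tilde u(t)-U(t)\to0$ exponentially in $H^{1}$.

\section{Energy Estimate}\label{sen}

Time is real in this section. We can afford to lose a factor $e^{o(T)}$, which makes the argument short.

\begin{theorem}\label{energy}
The solution $\tilde u$ exists on $[0,\infty)$, and $\norm{\tilde u(t)-U(t)}_{H^{1}}\leq e^{-kT+o(T)}$ there. Moreover, fix $c>0$. Let $\psi$ be an odd solution of \eqref{NLS} such that $\eta:=\norm{\psi(t_{0})-U(t_{0})}_{H^{1}}\leq e^{-cT}$ for some $t_{0}\in[-1,2v^{-3}]$. Then $\psi$ exists on $[-1,2v^{-3}]$, and on this interval
\[
\norm{\psi(t)-U(t)}_{H^{1}}\leq e^{o(T)}\big(\eta+e^{-kT}\big).
\]
\end{theorem}

\begin{proof}
\textbf{Step 1.} (A residual in $H^{1}$.) By Theorem \ref{app}(c), the Cauchy estimate and \eqref{Dt}, the norms of $\Lambda(U)$ in $L^{2}(0,\infty)$ and of $\partial_{t}\Lambda(U)$ in $H^{-1}(0,\infty)$ are $O(e^{-kT}q^{1.8})$. Let $f=J(1-\partial_{x}^{2})^{-1}\Lambda(U)$, with the Dirichlet condition at $0$. Then
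\[
\Lambda(U+f)=\partial_{t}f-Jf-J\big(N(U+f)-N(U)\big).
\]
So both $f$ and $\Lambda(U+f)$ are $O(e^{-kT}q^{1.8})$ in $H^{1}_{0}(0,\infty)$.

\textbf{Step 2.} (The modulation directions.) Norms are now those of $H^{1}_{0}(0,\infty)$. The function $r=e^{-J\gamma}(\psi-U-f)$ satisfies, while $\norm r\leq1$,
\[
(\partial_{t}+J\mathcal L)r=O(\mathsf f),\qquad\mathsf f=q^{1.8}\norm{r}+\norm{r}^{2}+e^{-kT}q^{1.8}.
\]
Write $r=r^{\perp}+\sum b_{j}Z_{j}$ with $r^{\perp}=\Pi_{p}r$. By \eqref{jordan} and $|m|\lesssim q^{1.8}$,
\[
(\partial_{t}+J\mathcal L)r^{\perp}+(\dot b_{1}-b_{2})Z_{1}+\dot b_{2}Z_{2}+\dot b_{3}Z_{3}+\big(\dot b_{4}-\tfrac P2b_{2}-b_{3}\big)Z_{4}=O(\mathsf f).
\]
As in \eqref{RZ}, the pairing of the first term with $JZ_{l}$ is $O(q^{1.8}\norm{r^{\perp}})$. Therefore
\begin{equation}\label{bj}
|\dot b_{2}|+|\dot b_{3}|\lesssim\mathsf f,\qquad|\dot b_{1}|+|\dot b_{4}|\lesssim|b_{2}|+|b_{3}|+\mathsf f,\qquad(\partial_{t}+J\mathcal L)r^{\perp}=O(\mathsf f).
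\end{equation}

\textbf{Step 3.} (The Lyapunov function.) Fix a smooth function $\chi$ which vanishes near $0$ and equals $1$ on $[1/2,\infty)$. Put
\[
E=\langle\mathcal Lr^{\perp},r^{\perp}\rangle-P\big\langle\chi(x/D)Jr^{\perp},\partial_{x}r^{\perp}\big\rangle.
\]
Extending $r^{\perp}$ by zero and using Lemma \ref{wein}, we get $E\approx\norm{r^{\perp}}^{2}$. Let $V=N'(\Phi)$. We differentiate $E$ using \eqref{bj}; the computation is justified by regularization. Terms containing a derivative of $\chi$ carry a factor $|P|/D\lesssim v/D$. The result is
\[
\dot E=-P\big\langle(\partial_{D}V+\chi(x/D)\partial_{x}V)r^{\perp},r^{\perp}\big\rangle+O\big((v/D+q^{1.8})\norm{r^{\perp}}^{2}+\mathsf f\norm{r^{\perp}}\big).
\]
Since $(\partial_{D}+\partial_{x})S=0$, \eqref{SI} gives $\partial_{D}V+\chi(x/D)\partial_{x}V=O(q^{0.9})$. So the first term is absorbed by the error.

\textbf{Step 4.} (Conclusion.) Let $\epsilon(t)=\sqrt v/(1+v|t|)$. Then $v/D+|\dot\epsilon|/\epsilon\lesssim\epsilon$ and $q^{1.8}\lesssim\epsilon^{2}$. The quantity
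\[
\mathcal N=\sqrt E+|b_{2}|+|b_{3}|+\epsilon(|b_{1}|+|b_{4}|)
\]
satisfies $\epsilon\norm r\lesssim\mathcal N\lesssim\norm r$. As long as $\norm r\leq\epsilon^{2}$, the previous steps give
\[
|\dot{\mathcal N}|\lesssim\epsilon\,\mathcal N+e^{-kT}e^{-vt}.
\]
The Gronwall factor is at most $C(1+v|t-t'|)^{C/\sqrt v}$, which is $e^{o(T)}$ on $[-1,2v^{-3}]$. A continuity argument proves the second statement.

For $\psi=\tilde u$, the remainder decays exponentially, so $\norm r\leq\epsilon^{2}$ for large $t$ and we may integrate from $+\infty$. This gives
\[
\mathcal N(t)\lesssim e^{-kT}e^{-vt}\int_{0}^{\infty}(1+vt')^{C/\sqrt v}e^{-vt'}dt'\leq e^{-kT+o(T)}e^{-vt}.
\]
Thus the condition $\norm r\leq\epsilon^{2}$ persists down to $t=0$, which proves the first statement.
\end{proof}

\section{Orbital Stability of two Solitary Waves}\label{sorb}

Let $\psi$ be an odd solution with the same mass and energy as $u$. Write $\psi^{+}=\mathbf 1_{x>0}\psi\in H^{1}(\R)$ and
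\[
\delta(t)=\inf_{\gamma,\zeta\in\R}\norm{\psi^{+}(t)-e^{i\gamma+ivx/2}\phi(x-\zeta)}_{H^{1}(\R)},\qquad T_{1}=v^{-3}.
\]

\begin{theorem}\label{orb}
There are $\delta_{*},c,C>0$ such that the following holds for small $v$. If $\delta(t_{0})\leq\delta_{*}$, then $\psi$ exists on $[t_{0},\infty)$, and there are $C^{1}$ functions $\zeta>0$ and $\gamma$ on this interval with
\begin{equation}\label{orb1}
\norm{\psi(t)-e^{i\gamma}\overline{W_{\zeta}}}_{H^{1}}+|\dot\zeta-v|+|\dot\gamma-1+v^{2}/4|\leq C\delta(t)\leq C^{2}\delta(t_{0}).
\end{equation}
If $t_{0}=T_{1}$, $\delta(T_{1})\leq v^{2}$ and $\zeta(T_{1})\geq\frac34vT_{1}$, then for $t\geq T_{1}$ we have $\zeta(t)\geq\frac34vt$ and
\begin{equation}\label{orb2}
\delta(t)^{2}+e^{-vt/2}\geq(T_{1}/t)^{C}\big(c\,\delta(T_{1})^{2}-Ce^{-vT_{1}/2}\big).
\end{equation}
\end{theorem}

\begin{proof}
By oddness and \eqref{pure}, $Q(\psi^{+})=Q_{1}$ and $H(\psi^{+})=H(\phi)+v^{2}Q_{1}/8$. Hence
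\[
H(e^{-ivx/2}\psi^{+})-H(\phi)=\frac v2G(t),\qquad G(t):=\frac{vQ_{1}}{2}-M(\psi^{+}(t)).
\]
By Lemma \ref{wein}, $\delta^{2}\approx vG$ while $\delta$ is small. For $H^{2}$ solutions we have $\frac{d}{dt}M(\psi^{+})=|\psi_{x}(t,0)|^{2}$. By approximation, $G$ is non-increasing. A continuity argument gives $\delta(t)\lesssim\delta(t_{0})$ and global existence.

Define $\zeta,\gamma$ by the implicit function theorem, imposing that $e^{-i\gamma-ivx/2}\psi^{+}-\phi(\cdot-\zeta)$ be orthogonal to $(\chi_{0}\phi')(\cdot-\zeta)$ and $i(\chi_{0}\phi)(\cdot-\zeta)$. Here $\chi_{0}\geq0$ is a fixed even bump function. Since $\psi^{+}$ vanishes for $x<0$, the center $\zeta$ is large. The test functions are thus supported in $x>0$, where $\psi^{+}$ solves \eqref{NLS}. Differentiating the two conditions gives the bounds for $\dot\zeta$ and $\dot\gamma$. The $H^1$ bound in \eqref{orb1} follows from $\psi(x)=\psi^{+}(x)-\psi^{+}(-x)$.

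In the second case $\zeta(t)\geq\frac34vt$ by \eqref{orb1}. So $\norm{\psi}^{2}_{H^{1}(0,vt/2)}\lesssim Y:=\delta^{2}+e^{-vt/2}$. Let
\[
G_{\chi}=\frac{vQ_{1}}{2}-\I\int_{0}^{\infty}\chi\Big(\frac{x}{vt}\Big)\bar\psi\psi_{x}\,dx.
\]
Then $|G_{\chi}-G|\lesssim Y$, and the local conservation law for the momentum gives $|\dot G_{\chi}|\lesssim Y/(vt)$. Thus $\tilde Y=vG_{\chi}+e^{-vt/2}$ satisfies $\tilde Y\approx Y$ and $\frac{d}{dt}\tilde Y\geq-C\tilde Y/t-ve^{-vt/2}$. Multiplying by $(t/T_{1})^{C}$ and integrating proves \eqref{orb2}.
\end{proof}

\section{Proof of Theorem \ref{upper}}\label{sup}

Let $\lambda\in(0,\lambda_{1})$ and $k\geq1$, and let $U$ be given by Theorem \ref{app}. Consider the reversed solution
\[
\psi(t)=\overline{\tilde u(-t)}.
\]
By \eqref{ImU} and the first part of Theorem \ref{energy}, $\norm{\psi(0)-U(0)}_{H^{1}}\leq e^{-\lambda T+o(T)}$. The second part then gives
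\begin{equation}\label{psiU}
\norm{\psi(t)-U(t)}_{H^{1}}\leq e^{-\lambda T+o(T)}\qquad\text{for }0\leq t\leq2T_{1}.
\end{equation}
By \eqref{SI} and \eqref{dec}, $\mathbf 1_{x>0}U(t)$ is within $O(v^{0.9}e^{-0.9vt})$ of a soliton of frequency $1$ and velocity $v$. So, on $[0,T_{1}]$,
\[
\delta(t)\lesssim v^{0.9}e^{-0.9vt}+e^{-\lambda T+o(T)}.
\]
Theorem \ref{orb} with $t_{0}=T_{1}$ extends this bound to all $t\geq0$. With $t_{0}=0$, it provides the functions $\zeta,\gamma$. Finally,
\begin{equation}\label{back}
u(t)=e^{-i\gamma_{*}}\overline{\psi(t_{*}-t)},
\end{equation}
and $t_{*}-t\geq|t|$ for $t\leq0$. Taking $\lambda>(1-\varepsilon)\lambda_{1}$ and undoing the scaling, we obtain Theorem \ref{upper}.\qed

\section{Proof of Theorem \ref{lower}}\label{slow}

We keep the notation of Section \ref{sup}. The parameters $\lambda$ and $k$ will be chosen in Step 5. Hypothesis (H4) states that
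\[
\mathsf b:=\frac{Q_{1}}{4Q_{1}'}\neq\frac12.
\]

\textbf{Step 1.} (The defect controls $\I U(0)$.) We claim that
\begin{equation}\label{red}
\norm{\I U(0)}_{L^{2}}\leq e^{o(T)}\big(\delta(T_{1})+e^{-kT}\big).
\end{equation}
For $|t-T_{1}|\leq1$, the function $\mathbf 1_{x>0}U(t)$ is within $e^{-1/(2v^{2})}$ of an exact soliton of velocity $v$. By \eqref{psiU}, the optimal position and phase in the definition of $\delta(T_{1})$ are exponentially close to those of $U(T_{1})$. So there are $t_{1},\gamma_{1}=O(e^{-\lambda T/2})$ with
\[
\norm{\psi(T_{1})-e^{i\gamma_{1}}U(T_{1}+t_{1})}_{H^{1}}\lesssim\delta(T_{1})+e^{-1/(2v^{2})}.
\]
Apply Theorem \ref{energy} to $e^{-i\gamma_{1}}\psi(t-t_{1})$, and recall that $\psi(0)=\overline{\tilde u(0)}$. We obtain
\[
\norm{\overline{U(0)}-e^{i\gamma_{1}}U(t_{1})}_{H^{1}}\leq\eta:=e^{o(T)}\big(\delta(T_{1})+e^{-kT}\big).
\]

For a function $f$ near $\Phi_{p(0)}$, the equations $\langle e^{-J\gamma}f-\Phi_{p},JZ_{l}\rangle=0$ determine $(p,\gamma)$ near $(p(0),0)$ as a Lipschitz function of $f$. Indeed, the matrix $\langle Z_{j},JZ_{l}\rangle$ is invertible. For $f=\overline{U(0)}$ the solution is $(p(0),0)$, because $P(0)=0$. For $f=e^{i\gamma_{1}}U(t_{1})$ it is $(p(t_{1}),\gamma_{1}+\gamma(t_{1}))$. Hence $|P(t_{1})|+|\gamma_{1}+\gamma(t_{1})|\lesssim\eta$. On $[-1,1]$ we have $\dot P\approx v^{2}$, so $|t_{1}|+|\gamma_{1}|\lesssim\eta/v^{2}$. Since $\norm{\partial_{t}U}_{L^{2}}\lesssim1$, \eqref{red} follows.

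\textbf{Step 2.} (The function $\mathcal A$.) For $f\in\C^{2}$ write $f^{\sharp}=f_{1}+if_{2}$, so that $(Jf)^{\sharp}=if^{\sharp}$. For $|\kappa|<1$, put $\tau=1-\kappa^{2}$ and $t_{\infty}=(1+i)(k+4)T$. Define
\begin{gather*}
B_{n}(t,\kappa)=e^{-it}\int_{\Gamma_{d(t)}}\sinh(\kappa x)\,N(U[w_{n}])^{\sharp}\,dx,\\
\mathcal A_{n}^{+}(\kappa)=\int_{0}^{t_{\infty}}e^{i\tau t}B_{n}(t,\kappa)\,dt,\qquad\mathcal A_{n}(\kappa)=\mathcal A_{n}^{+}(\kappa)+\overline{\mathcal A_{n}^{+}(\bar\kappa)},\qquad\mathcal A=\mathcal A_{n_{2}}.
\end{gather*}
These functions are holomorphic in $\kappa$, since $|\Phi+w_{n}^{\perp}|\lesssim e^{-\frac23|x-d|}$ and $N$ vanishes to third order at $0$.

Let $\kappa\in i[-\frac12,\frac12]$, so that $\tau\geq1$, and let $\mathcal J(t,\kappa)=\int_{\Gamma_{d}}\sinh(\kappa x)U^{\sharp}dx$. Integration by parts gives
\[
\frac{d}{dt}\big(e^{-i\kappa^{2}t}\mathcal J\big)=ie^{i\tau t}B_{n_{2}}+O(e^{-kT})\qquad\text{on }[0,t_{\infty}].
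\]
Moreover $|e^{-i\kappa^{2}t}\mathcal J|\lesssim|e^{i\tau t}|\leq e^{-kT}$ at $t=t_{\infty}$. Thus $\mathcal J(0,\kappa)=-i\mathcal A^{+}_{n_{2}}(\kappa)+O(Te^{-kT})$. Subtracting the conjugate of this identity at $\bar\kappa$, we get
\[
\mathcal A(\kappa)=-2\int_{0}^{\infty}\sinh(\kappa x)\I U(0,x)\,dx+O(Te^{-kT}).
\]
The contribution of $x>v^{-2}$ is negligible. By \eqref{red},
\begin{equation}\label{Aim}
a_{v}:=\sup_{i[-1/2,1/2]}|\mathcal A|\leq e^{o(T)}\big(\delta(T_{1})+e^{-kT}\big).
\end{equation}

\textbf{Step 3.} (Upper bound for $\mathcal A$.) Let $\mathcal S=\{|\kappa|<1:\ |\arg(1-\kappa^{2})|<\pi/8\}$. This open set contains $(-1,1)$ and $i(-1,1)$. We claim that
\begin{equation}\label{Aup}
|\mathcal A(\kappa)|\leq v^{-C}e^{-T\min(\Ree\tau,\lambda)}\qquad\text{in }\mathcal S.
\end{equation}
For $|t|\lesssim T$ we have $|B_{n}|\leq v^{-C}$ and
\[
|B_{n}-B_{n'}|\leq v^{-C}\tn{w_{n}-w_{n'}}_{2,\sigma_{0}}.
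\]
The weak norm suffices here. Indeed, $|N(f)-N(g)|\lesssim(|f|+|g|)^{2}|f-g|$, and the first factor decays like $e^{-\frac43|x-d|}$.

Let $n\leq n_{1}$. By Theorem \ref{app}(b), $B_{n}(t,\kappa)$ is real when $t$ is imaginary and $\kappa$ is real. So a path along the imaginary $t$-axis contributes nothing to $\mathcal A_{n}(\kappa)$ for real $\kappa$, and by analyticity for all $\kappa$. In $\mathcal A_{n}$ and in $\mathcal A_{n}-\mathcal A_{n-1}$, we may therefore integrate along the following path $\Upsilon_{n}\subset\Omega_{n}$. It starts at $i(h_{n}-1)$, follows the direction $e^{i\pi/4}$ up to the height $\I t_{\infty}$, and continues horizontally to $t_{\infty}$.

In $\mathcal S$ we have $|\I\tau|\leq\frac12\Ree\tau$. Hence $|e^{i\tau t}|\lesssim e^{-h_{n}\Ree\tau}$ on $\Upsilon_{n}$, and $|e^{i\tau t}|\leq1$ on $[0,t_{\infty}]$. Since $e^{K}=1/v$, Theorem \ref{app}(a) gives $|\mathcal A_{0}|\leq v^{-C}e^{-T\Ree\tau}$ and
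\begin{equation}\label{tele}
|\mathcal A_{n}-\mathcal A_{n-1}|\leq v^{-C}e^{-T\Ree\tau}e^{(\Ree\tau-\lambda)n(\ell+3)},\qquad|\mathcal A-\mathcal A_{n_{1}}|\leq v^{-C}e^{-\lambda T}.
\end{equation}
As $n_{1}(\ell+3)\leq T$, summation proves \eqref{Aup}.

\textbf{Step 4.} (Asymptotics near $\kappa=1$.) In this step $\tau=K^{-2}$ and $\kappa=\sqrt{1-\tau}$. We claim that
\begin{equation}\label{signal}
\mathcal A(\kappa)=2\pi a_{\infty}c_{0}\Big(\mathsf b-\frac12+o(1)\Big)\frac{e^{-\tau T}}{\tau}.
\end{equation}
By \eqref{tele}, we may replace $\mathcal A$ by $\mathcal A_{n}$ with $n=\lceil K^{3/2}\rceil$, at the cost of an error $o(e^{-\tau T})$. All parameters below refer to $w_{n}$. Put $z=T+it$, so that
\[
e^{i\tau t}=e^{-\tau T}e^{\tau z},\qquad e^{d}=c_{0}\sin(vz)/v,\qquad\dot d=iv\cot(vz).
\]
The path $\Upsilon_{n}$ starts at a real point $z_{0}\approx K^{3/2}$, in the direction $e^{3\pi i/4}$. Its part with $|z|>K^{4}$ contributes $o(e^{-\tau T})$. On the remaining part, $\varrho\approx q\approx1/|z|$ and $v=O(|z|^{-10})$.

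We first compute the phase. Since $JZ_{4}=-\Phi$, the equation $\langle R,JZ_{4}\rangle=0$ reads $\frac{d}{dt}\langle\Phi,\Phi\rangle=O(q^{3.6})$; see \eqref{Phieq} and \eqref{RZ}. Integrating from $+\infty$, we find throughout $\Omega_{n}$
\[
Q_{\omega}-2\langle S,\check S\rangle=\langle\Phi,\Phi\rangle=Q_{1}+O(\varrho^{2.6}).
\]
Now use Lemma \ref{force}, \eqref{ball} and $2a_{\infty}^{2}e^{-2d}=Q_{1}\ddot d/4$. With real constants $c_{3},c_{4}$,
\[
\omega-1=\mathsf b\,d\ddot d+c_{3}\ddot d+O(\varrho^{2.6}),\qquad\dot\gamma-1=\mathsf b\,d\ddot d+c_{4}\ddot d+\tfrac14\dot d^{2}+O(\varrho^{2.6}).
\]
Recall that $\dot d^{2}=v^{2}-\ddot d$. We integrate from $0$ to $t+T$ along a segment, and then horizontally back to $t$. For $t\in\Upsilon_{n}$ with $|z|\leq K^{4}$, this yields
\begin{equation}\label{phase}
\gamma-t=\mathsf b\,d\dot d+c_{5}\dot d+O(\varrho^{3/2}),\qquad c_5\in\R.
\end{equation}

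Next we compute $B_n$. We may replace $N(\Phi+w_{n}^{\perp})$ by $N(S)$ and $\sinh(\kappa x)$ by $\frac12e^{\kappa x}$, and integrate over $y=x-D\in\R$. By \eqref{SI} and $\tn{w_{n}}_{2,2/3}\leq1$, the relative error is $O(q^{1.8})$. Let $\mathsf n_{\omega}(\kappa)=\int_{\R}e^{\kappa y}F'(\phi_{\omega}^{2})\phi_{\omega}\,dy$. Then
\[
B_{n}=\tfrac12e^{i(\gamma-t)}e^{\kappa D}\big(\mathsf n_{\omega}(\kappa+iP/2)+O(q^{1.8})\big).
\]
By \eqref{2a}, $\mathsf n_{1}(\kappa)=2a_{\infty}+o(1)$. Inserting \eqref{ball} and \eqref{phase}, we obtain
\[
B_{n}=\tfrac12\mathsf n_{1}(\kappa)c_{0}^{\kappa}\Big(z^{\kappa}-\mathsf b\,z^{\kappa-1}\ln z+c_{6}z^{\kappa-1}+O(|z|^{-1/2})\Big),
\]
where $c_{6}=c_{6}(\kappa)$ is real and bounded.

The coefficients are real and $dt=-i\,dz$. So in $\mathcal A_{n}=2\Ree\mathcal A_{n}^{+}$, the ray and its mirror image combine into a Hankel contour $\mathcal H$. The explicit terms may be integrated to infinity, with a negligible error. We use
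\[
\frac{1}{2\pi i}\int_{\mathcal H}e^{\tau z}z^{\nu}dz=\frac{\tau^{-\nu-1}}{\Gamma(-\nu)}
\]
and its derivative in $\nu$. Since $1-\kappa=\tau/2+O(\tau^{2})$, the three explicit terms give, in order,
\[
-\frac{1+o(1)}{2\tau},\qquad\frac{\mathsf b+o(1)}{\tau},\qquad O(1).
\]
The remainder gives $O(\tau^{-1/2})$, because $\tau z_{0}\to0$. This proves \eqref{signal}.

\textbf{Step 5.} (Analytic continuation.) Regard $\mathcal A$ as a function of $\tau$, through $\kappa=\sqrt{1-\tau}$, in the sector $\{|\arg\tau|<\pi/8,\ \Ree\tau<\lambda\}$. By \eqref{Aup}, the function $\mathcal F=v^{C}e^{\tau T}\mathcal A$ is bounded by $1$ there. By \eqref{signal} and (H4), $|\mathcal F(K^{-2})|\geq v^{C}$.

Let $\mathcal D$ be a fixed closed disc in the sector. Join $K^{-2}$ to $\mathcal D$ by a chain of $O(\ln K)$ overlapping discs, with radii proportional to their distances from the origin. At each link, the three-circle theorem shows that $-\ln\sup|\mathcal F|$ increases by at most a constant factor. Therefore
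\[
-\ln\sup_{\mathcal D}|\mathcal F|\leq K^{C}=o(T).
\]
Since $\Ree\tau<\lambda<1$ in $\mathcal D$, we conclude that, for small $v$,
\begin{equation}\label{big}
\sup_{\tau\in\mathcal D}|\mathcal A|\geq e^{-T}.
\end{equation}

In the general case, take $\lambda=\lambda_{1}/2$ and a small disc $\mathcal D$ centered at $\lambda/2$. Apply the two-constants theorem in $\mathcal S\setminus i[-\frac12,\frac12]$, using \eqref{Aup}. It gives $e^{-T}\leq v^{-C}a_{v}^{\theta}$, where $\theta>0$ depends only on $\lambda_{1}$. Choosing $k=2+1/\theta$, we deduce from \eqref{Aim} that
\[
\delta(T_{1})\geq e^{-(1+1/\theta)T}.
\]

If $\lambda_{1}=1$, take $r>0$ small, $\lambda=1-r^{2}$ and $k=3$. Choose $\mathcal D$ so that the corresponding values of $\kappa$ satisfy $|\kappa-2r|\leq r/2$. In the half-disc $\{|\kappa|<3r,\ \Ree\kappa>0\}$, \eqref{Aup} gives $|\mathcal A|\leq v^{-C}e^{-(1-9r^{2})T}$. The two-constants theorem and \eqref{big} now give
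\[
e^{-T}\leq a_{v}^{\theta}\big(v^{-C}e^{-(1-9r^{2})T}\big)^{1-\theta},
\]
where, by scaling, $\theta>0$ is independent of $r$. By \eqref{Aim},
\[
\delta(T_{1})\geq e^{-(1+9r^{2}/\theta+o(1))T},
\]
and $r$ is arbitrarily small.

\textbf{Step 6.} (Conclusion.) The hypotheses of \eqref{orb2} hold by \eqref{psiU}. In view of Step 5, the exponential terms in \eqref{orb2} are negligible, so $\delta(t)\gtrsim(T_{1}/t)^{C}\delta(T_{1})$ for $t\geq T_{1}$. Suppose that $\psi(t)$ is within a small distance $\eta$ of $e^{i\gamma}\overline{W_{\zeta}}$, with $\zeta\geq0$. Then $\zeta=\zeta(t)+O(1)\geq\frac23vt$, and restriction to $x>0$ gives $\delta(t)\lesssim\eta+e^{-vt/2}$. The last term is again negligible. By \eqref{back}, this bounds $\mathbf d$ from below. Undoing the scaling, we obtain Theorem \ref{lower}.\qed

\appendix
\section{Verification of the hypotheses}

Here $\omega$ is again an arbitrary admissible frequency.

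\begin{lemma}
If $\deg F\geq3$, the set of admissible frequencies at which (H4) fails has no admissible accumulation point. For \eqref{CQ}, this set is empty.
\end{lemma}

\begin{proof}
Let $g(s)=F(s)/s$, a polynomial of degree $n\geq2$. Since $(\phi_{\omega}')^{2}=\phi_{\omega}^{2}(\omega-g(\phi_{\omega}^{2}))$,
\[
Q_{\omega}=\int_{0}^{y_{0}^{2}}\frac{ds}{\sqrt{\omega-g(s)}}.
\]
This is analytic in $\omega$, and (H4) says that $(Q_{\omega}/\sqrt\omega)'\neq0$. If the zeros accumulated, we would have $Q_{\omega}=c\sqrt\omega$ on an interval, with $c>0$. Continue this identity to infinity in the upper half-plane, avoiding the critical values of $g$ and eventually following a ray. The integral is then taken along a path from $0$ to a simple root of $g(s)=\omega$. Under the substitution $s=\omega^{1/n}s'$, the roots converge to distinct nonzero points. So the integral is $O(|\omega|^{1/n-1/2})$, and it stays bounded. This is a contradiction.

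For \eqref{CQ}, the function $g(s)=as/2+bs^{2}/3$ is increasing on $[0,y_{0}^{2}]$. Its inverse $h$ has a second derivative of constant nonzero sign. The formula $Q_{\omega}/\sqrt\omega=\int_{0}^{1}h'(\omega\theta)(1-\theta)^{-1/2}d\theta$ proves (H4).
\end{proof}

Finally, consider \eqref{CQ} with $a=1$, $b=-1$. Every $\omega\in(0,3/16)$ is admissible, and
\[
\phi_{\omega}^{2}\leq\frac{4\omega}{1+\sqrt{1-16\omega/3}};
\]
see \cite{Ma}. The absence of internal modes for this model goes back to \cite{PKA}. For $\omega\leq9/50$, where $\phi_{\omega}^{4}\leq2\omega$, it can be checked as follows. Let
\[
\mathsf S=\phi_{\omega}\partial_{x}\phi_{\omega}^{-1},\qquad M_{+}=-\partial_{x}^{2}+\omega-\tfrac13\phi_{\omega}^{4},\qquad M_{-}=-\partial_{x}^{2}+\omega+\phi_{\omega}^{4}.
\]
By \cite[Lemma 2]{Ma}, $\mathsf S^{2}L_{+}L_{-}=M_{+}M_{-}\mathsf S^{2}$. The kernel of $\mathsf S^{2}$ is spanned by $\phi_{\omega}$ and $x\phi_{\omega}$, which are annihilated by $L_{+}L_{-}$. An internal mode of frequency $\nu\in(0,\omega)$ would thus give nonzero real functions $f,g\in H^{2}$ with $M_{-}f=\nu g$ and $M_{+}g=\nu f$. Then
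\[
\int(f')^{2}+(g')^{2}+(\omega+\phi_{\omega}^{4})f^{2}+(\omega-\tfrac13\phi_{\omega}^{4})g^{2}-2\nu fg=0.
\]
This is impossible, because $(\omega+\phi_{\omega}^{4})(\omega-\frac13\phi_{\omega}^{4})\geq\omega^{2}>\nu^{2}$.

\end{document}
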